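\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\el}{\langle}
\newcommand{\er}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\bph}{\bar\varphi}
\newcommand{\g}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\oo}{\infty}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\hG}{\widehat G}
\newcommand{\tin}{t^{\mathrm{in}}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Triviality with two components]
{The XY and complex $\ph^4$ models are\\ trivial in four dimensions}
\author{Claude}
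\date{Autonomous unpublished manuscript}

\begin{abstract}
The scaling limits of the XY model and of the two-component $|\ph|^4$ model on
$\ZZ^4$ are shown to be Gaussian, both at the critical point and along every
approach to it from the symmetric phase. No restriction is placed on the quartic
coupling. The corresponding one-component theorem is due to Aizenman and
Duminil-Copin. Correlations are first written in terms of continuous-time
backbones. A switching lemma is then proved for a pair of systems, one of which is
depleted relative to the other. It identifies certain products of correlations as
the entries of a Gram matrix. This yields a mixing property for backbones, and
thence the factor that is missing from the classical tree bound in four dimensions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Our knowledge of strongly coupled lattice fields in high dimensions rests largely
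on path representations. Aizenman \cite{aiz} used random currents, and Fr\"ohlich
\cite{fro} used random walks, to show that the scaling limits of $\ph^4$ models are
Gaussian, or `trivial', in five or more dimensions. Fr\"ohlich's argument applies
to fields with one or two components. In four dimensions both arguments just fail,
and triviality was for a long time known only at weak coupling, by renormalization
\cite{gk,bbs}. Aizenman and Duminil-Copin \cite{adc} settled the four-dimensional
problem for the Ising and one-component $\ph^4$ models; see also \cite{panis}.
Their proof depends on the switching lemma for Ising currents, and it does not
cover two-component fields. For these, the non-perturbative results known to us are
confined to dimensions $d\ge5$; see \cite{dmps} and the account in \cite{dl}. The
purpose of this article is to treat $d=4$.

Let $\nu$ be one of the following measures on $[0,\oo)$:
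\begin{equation}\label{nu}
\nu(d\xi)=e^{-\lambda\xi^2-b\xi}\,d\xi\quad(\lambda>0,\ b\in\RR),
\qquad\text{or}\qquad \nu=\delta_\beta\quad(\beta>0).
\end{equation}
For finite $\La\subseteq\ZZ^4$, let $\el\cdot\er_\La$ be the probability measure on
fields $\ph_x=\sqrt{\xi_x}\,e^{i\theta_x}$, $x\in\La$, that is proportional to
\begin{equation}\label{model}
\exp\Bigl\{\sum_{xy}\Re(\ph_x\bph_y)\Bigr\}\prod_{x\in\La}\nu(d\xi_x)\,\frac{d\theta_x}{2\pi},
\end{equation}
the sum being over the edges of $\La$. The first choice in \eqref{nu} gives the
two-component $|\ph|^4$ model, with the nearest-neighbour coupling scaled to $1$.
The second gives the XY model at inverse temperature $\beta$. Correlations increase
with $\La$, and we write $\el\cdot\er$ for their limits as $\La\uparrow\ZZ^4$. Let
$$
G(x)=\el\ph_0\bph_x\er,\qquad \chi=\sum_xG(x).
$$
We call $\nu$ \emph{subcritical} if $\chi<\oo$. We call it \emph{critical} if
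$\beta$ is the supremum of the subcritical values or, in the quartic case, if $b$
is the infimum of the subcritical values for the given $\lambda$.

Let $B_L=[-L,L]^4\cap\ZZ^4$. For bounded $f:\RR^4\to\CC$ with compact support, the
rescaled field is
$$
Y_{f,L}=\frac1{\sqrt{\Sigma_L}}\,\Re\sum_xf(x/L)\ph_x,
\qquad \Sigma_L=\sum_{x,y\in B_L}G(x-y).
$$
Our main results are as follows.

\begin{theorem}\label{main}
There exists a sequence $\eps_L\to0$ with the following property. Let $\nu$ be
subcritical or critical, and let $f$ vanish outside $[-1,1]^4$ and satisfy
$|f|\le1$. Then $Y=Y_{f,L}$ satisfies
$$
\bigl|\el e^{\zeta Y}\er-e^{\zeta^2\el Y^2\er/2}\bigr|
\le\eps_L|\zeta|^4e^{|\zeta|^2/4},\qquad\zeta\in\CC,\ L\ge2.
$$
\end{theorem}

\begin{theorem}\label{triv}
Let $(\nu_j)$ be any sequence of subcritical or critical measures, and let
$L_j\to\oo$. If the fields $(Y_{f,L_j}:f\in C_{\mathrm c}(\RR^4,\CC))$ converge in
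the sense of finite-dimensional distributions, then the limit is Gaussian.
\end{theorem}

The sequence $(\eps_L)$ does not depend on $\nu$. Thus Theorem \ref{triv} covers
massive as well as massless limits, however the bare parameters are tuned within
the symmetric phase.

Our method resembles the scheme by which Bj\"ornberg and Grimmett \cite{bg} carried the
random-current method over to a continuous setting. It has two parts. A correlation
is written as an integral over continuous backbones, each weighted by the partition
function of what remains when the backbone is removed. Two copies of the system are
then compared by fixing the union of their bonds and redistributing these bonds
between the copies. For a two-component field the bonds are directed, and
redistribution no longer produces a connection probability. It produces an inner
product instead, and the Cauchy--Schwarz inequality takes over the role played by
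connectivity in the Ising model.

The article is arranged as follows. Section \ref{sec-def} contains the definitions
and the principal estimate, Theorem \ref{avoid}. The backbone representation is the
subject of Section \ref{sec-rep}. The switching lemma is proved in Section
\ref{sec-sw}, where it is used to obtain a mixing theorem. Theorem \ref{avoid} is
proved in Section \ref{sec-pf}, and Theorems \ref{main} and \ref{triv} are deduced
from it in Section \ref{sec-cons}.

\begin{remark}\label{credit}
Several ingredients come from earlier work. The expansion of Section
\ref{ssec-exp} is that of Brydges, Fr\"ohlich and Spencer \cite{bfs}, and its use
in bounding deviations from Wick's law goes back to \cite{fro}; see also
\cite{ffs}. The plan of improving the tree bound by finding intersections on many
scales, and of using switching to decouple these scales, is taken from \cite{adc},
as are the estimates of Section \ref{ssec-two}. The positivity behind Theorem
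\ref{sl} is that of Ginibre \cite{gin}. A switching identity for two copies of the
XY model, in terms of coloured directed loops, was found by van Engelenburg and Lis
\cite{el}. The closing second-moment argument is modelled on that for simple random
walks \cite{law}. The principal new steps are Theorem \ref{mix} and Lemma
\ref{dense}.
\end{remark}

\section{Depleted systems and their backbones}\label{sec-def}

Unless otherwise stated, $\nu$ is subcritical. We write $|x|$ for the supremum
norm, $x\sim y$ for adjacency, and
$$
\rho(x)=(1+|x|)^{-2},\qquad \chi_L=\sum_{x\in B_L}G(x).
$$
A directed edge is written $e=(e^-,e^+)$, and we set $|e|=|e^+|$ and
$\rho(e)=\rho(e^+)$. The positive constants $c$, $C$ may change from line to line,
and never depend on $\nu$. The integral of $F$ under a measure $\mu$ is written
$\mu(F)$.

\subsection{Depletion}
For $\tau\ge0$, define a measure on $[0,\oo)$ by $\nu_\tau(A)=\nu(\tau+A)$. A
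\emph{depletion} is a finitely supported function $s:\ZZ^4\to[0,\oo)$, which in the
XY case is required to satisfy $s<\beta$. The depleted system is obtained from
\eqref{model} by using $\nu_{s_x}$ in place of $\nu$ at each $x$. In the quartic
case this adds a mass term, and in the XY case it shortens the spins. We write
$[F]_s$ for the unnormalized integral of $F$ in $\La$, and set
$$
Z_\La(s)=[1]_s,\qquad Z(s)=\lim_{\La\uparrow\ZZ^4}\frac{Z_\La(s)}{Z_\La(0)},
\qquad G_s(x,y)=\el\ph_x\bph_y\er_s.
$$
In the XY case, $[F]_s$ and $Z(s)$ are taken to be $0$ if some $s_x\ge\beta$.

\begin{lemma}\label{mono}
(a) The expectation of a monomial in the $\ph_x$, $\bph_x$ is non-negative,
increasing in $\La$, and decreasing in $s$. In particular, $G_s(x,y)\le G(x-y)$.

(b) The ratio $Z_\La(s+t)/Z_\La(s)$ is decreasing in $\La$. If $s\le s'$, and
$s=s'$ on the support of $t$, then
\begin{equation}\label{attract}
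\frac{Z(s+t)}{Z(s)}\le\frac{Z(s'+t)}{Z(s')}.
\end{equation}
\end{lemma}

\begin{proof}
Part (a) is Ginibre's inequality \cite{gin}. In the two cases of \eqref{nu}, the
derivative $-\partial\log Z_\La(s)/\partial s_x$ equals respectively
$$
2\lambda\bigl(\el|\ph_x|^2\er_{\La,s}+s_x\bigr)+b
\qquad\text{and}\qquad
\frac1{2(\beta-s_x)}\sum_{y\sim x}\el\ph_x\bph_y\er_{\La,s}.
$$
By (a), this is increasing in $\La$, and decreasing in $s_y$ for $y\ne x$. Part (b)
follows on integrating from $s$ to $s+t$.
\end{proof}

\subsection{Backbones}
A \emph{backbone} from $x$ to $y$ is a nearest-neighbour walk $(x_0,\dots,x_k)$
with $k\ge0$, $x_0=x$, $x_k=y$, together with a positive holding time for each of
its $k+1$ positions. We give the set $\Gamma(x,y)$ of such backbones the measure
$d\g$ that equals $2^{-k}$ times Lebesgue measure on the holding times. Let
$t=t(\g)$ be the \emph{local time}, so that $t_z$ is the total time spent at $z$.
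The support of $t$ is the \emph{range} of $\g$, and two backbones \emph{meet} if
their ranges intersect. Define
$$
\mu_s^{xy}(d\g)=\frac{Z(s+t(\g))}{Z(s)}\,d\g,\qquad\g\in\Gamma(x,y),
$$
and $\mu^{xy}=\mu_0^{xy}$. Time-reversal maps $\mu_s^{xy}$ to $\mu_s^{yx}$.

We shall see that $\mu_s^{xy}$ has total mass $G_s(x,y)$, and that $G\le C\rho$.
Therefore the quantity
$$
Q_a(x,x')=(\mu^{ax}\times\mu^{0x'})(\g\text{ and }\g'\text{ do not meet}),\qquad a\sim0,
$$
is at most $C\rho(x)\rho(x')$. This is the bound that just fails to give
triviality. Our principal estimate improves it.

\begin{theorem}\label{avoid}
Let $q(R)$ be the supremum of $Q_a(x,x')/[\rho(x)\rho(x')]$ over all subcritical
$\nu$, all $a\sim0$, and all $|x|,|x'|\ge R$. Then $q(R)\to0$ as $R\to\oo$.
\end{theorem}

\section{The backbone representation}\label{sec-rep}

\subsection{Expansion of correlations}\label{ssec-exp}
Let
$$
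I(x,y;x',y')=(\mu^{xy}\times\mu^{x'y'})(\g\text{ and }\g'\text{ meet}).
$$

\begin{theorem}[Backbone representation]\label{rep}
The measure $\mu_s^{xy}$ has total mass $G_s(x,y)$. With $\pi$ ranging over the
permutations of $\{1,\dots,n\}$, the difference
$$
\Delta_s=\sum_\pi\prod_iG_s(x_i,y_{\pi i})-\Bigl\el\prod_{i=1}^n\ph_{x_i}\bph_{y_i}\Bigr\er_s
$$
is non-negative, and
\begin{equation}\label{wick}
\Delta_0\le\sum_\pi\sum_{i<k}I(x_i,y_{\pi i};x_k,y_{\pi k})\prod_{l\ne i,k}G(x_l-y_{\pi l}).
\end{equation}
\end{theorem}

\begin{proof}
We start in a finite set $\La$. Let $A_\xi$ denote the average over the circle
$|\ph|^2=\xi$. For entire functions $F(\ph,\bph)$ we have
$A_\xi(\ph F)=\int_0^\xi A_{\xi'}(\partial F/\partial\bph)\,d\xi'$, as may be
checked on monomials. Hence, for polynomials $F$,
$$
[\ph_xF]_s=\int_0^\oo\Bigl[\frac{\partial F}{\partial\bph_x}
+\frac12\sum_{y\sim x}\ph_yF\Bigr]_{s+\tau1_x}\,d\tau.
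$$
We iterate this. For every $M$, the integrals $[\ph_yF]_{s+t}$ are
$O(e^{-M\sum_zt_z})$, so the remainder after $k$ steps is $O((4/M)^k)$. Therefore
$$
[\ph_xF]_s=\sum_y\int_{\Gamma(x,y)}\bigl[\partial F/\partial\bph_y\bigr]_{s+t(\g)}\,d\g.
$$
Taking $F=\bph_y$ gives the first claim in $\La$. By repeated use of the same
identity,
$$
\Bigl[\prod_i\ph_{x_i}\bph_{y_i}\Bigr]_s
=\sum_\pi\int Z_\La(s+t_1+\dots+t_n)\,d\g_1\cdots d\g_n,
$$
where $\g_i\in\Gamma(x_i,y_{\pi i})$ has local time $t_i$. Integrating out the
backbones one by one, and using Lemma \ref{mono}(a), we find that $\Delta_s\ge0$.

We now let $\La\uparrow\ZZ^4$. The weight of each backbone decreases to its limit.
By cutting a backbone at each of its jumps in turn, as in \eqref{cut} below, we see
that the number of jumps has integral at most $4\chi^2$, uniformly in $\La$. Thus
no mass is lost in the limit. Finally, if no two of the $\g_i$ meet, then
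$Z(t_1+\dots+t_n)\ge\prod_iZ(t_i)$ by \eqref{attract}. This and a union bound over
the pairs $i<k$ give \eqref{wick}.
\end{proof}

Cutting a backbone at a jump produces two backbones and a factor $\frac12$, and
local times add. By Theorem \ref{rep}, either piece may then be integrated out,
leaving a two-point function depleted by the other piece. In particular, if $N_e$
is the number of jumps along the directed edge $e$, then
\begin{equation}\label{cut}
\mu^{xy}(N_e)=\tfrac12\int G_t(e^+,y)\,\mu^{xe^-}(d\g)
=\tfrac12\int G_t(x,e^-)\,\mu^{e^+y}(d\g).
\end{equation}

\subsection{The two-point function}\label{ssec-two}
Let $g(n)=G(n,0,0,0)$, and let $\hG$ be the Fourier transform of $G$. We use three
classical facts.

The \emph{infrared bound} \cite{fss} states that $0\le\hG(p)\le C|p|^{-2}$ on
$[-\pi,\pi]^4$. It is proved on tori, whose two-point functions converge to $G$ in
$\ell^1$ when $\chi<\oo$, by the Simon--Lieb inequality \cite{riv,bfs}.

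The \emph{Messager--Miracle-Sol\'e inequality} \cite{mms} states that
$G(\vartheta x)\le G(x)$ whenever $\vartheta$ is a reflection of $\ZZ^4$ in a
coordinate or diagonal hyperplane having $0$ and $x$ on the same side. (It passes
from rotators to the quartic model by \cite{dn}.) It implies that
\begin{equation}\label{mms}
g(\|x\|_1)\le G(x)\le g(|x|),\qquad G(x)\le C|x|^{-4}\chi_{|x|}\quad(x\ne0).
\end{equation}

Thirdly, the model is \emph{reflection positive} in these hyperplanes.

The next lemma is proved for one-component fields in \cite[Sect.\ 5]{adc}. We
repeat the argument in order to confirm that it holds here.

\begin{lemma}\label{two}
(a) For $1\le\ell\le L$, we have $\chi_L/L^2\le C\chi_\ell/\ell^2$.

(b) $G\le C\rho$, and $|G(x+y)-G(x)|\le C|y||x|^{-3}$ if $x\ne0$, $|y|\le|x|/2$.

(c) For $\delta>0$ there exists $\kappa=\kappa(\delta)>0$ such that, if
$G(x)\ge\delta\rho(x)$, then $G(y)\ge\kappa\rho(y)$ for all $|y|\le\kappa|x|$.
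\end{lemma}

\begin{proof}
(a) By reflection positivity, in planes through sites and through edges,
\begin{equation}\label{spec}
\sum_{x_\perp}G(n,x_\perp)e^{ip_\perp\cdot x_\perp}=\int_{[0,1)}\omega^{|n|}\,\sigma_{p_\perp}(d\omega)
\end{equation}
for positive measures $\sigma_{p_\perp}$. It follows that $\hG(p)$ decreases, and
$(1-\cos p_1)\hG(p)$ increases, with $|p_1|$. Positivity in diagonal planes gives
the same representation for the sums over the planes $x_1-x_2=2n$. Hence, with
$\varpi=(\pi,\pi,0,0)$, the function $\hG(p)+\hG(p+\varpi)$ decreases in
$|p_1-p_2|\in[0,\pi]$ when $p_1+p_2$, $p_3$, $p_4$ are fixed.

Let $\|p\|_1\le1$. We claim that $\hG(p+\varpi)\le CG(0)$. If $G(0)\ge\frac18$,
this follows from the infrared bound. Otherwise, cutting at the first jump gives
$\chi\le G(0)(1+4\chi)$, so that $\hG\le\chi\le2G(0)$. Write
$\hat g(k)=\hG(k,0,0,0)$. Three applications of the diagonal monotonicity now give
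$\hG(p)\ge\hat g(\|p\|_1)-CG(0)$.

Let $k_\ell(x)=\prod_i(1-|x_i|/\ell)_+$. Its transform is non-negative, has
integral $(2\pi)^4$, is at most $C\ell^4$, and is at least $c\ell^4$ for
$\|p\|_1\le1/\ell$. Testing $G$ against $k_\ell$ gives
$\hat g(1/\ell)\le C\chi_\ell$. Therefore, for all $p$,
$$
\hG(p)\le\hat g(|p|)\le C\chi_\ell\bigl(1+(\ell|p|)^{-2}\bigr).
$$
Testing against $k_{2L}$ gives (a).

(b) The infrared bound gives $\chi_L\le CL^2$, whence $G\le C\rho$ by \eqref{mms}.
Suppose $x$ has non-negative coordinates, the largest being $x_1=n\ge2$. By
\eqref{spec}, $g$ is convex and
$$
G(x)-G(x+e_1)\le g(n)-g(n+1)\le Cn^{-3}.
$$
Also $G(x+e_1)\le G(x+e_i)\le G(x)$ for each $i$, by the
Messager--Miracle-Sol\'e inequality. The claim follows by symmetry, on summing
along a path.

(c) We may assume $|x|$ is large. By \eqref{mms} and (a),
$\chi_\ell\ge c\delta\ell^2$ for $1\le\ell\le|x|$. On the other hand
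$\chi_{K\ell}\le C\ell^2+C(K\ell)^4g(\ell)$. For a suitable $K=K(\delta)$, it follows
that $g(\ell)\ge c(\delta)\ell^{-2}$ whenever $K\ell\le|x|$. Now use \eqref{mms}.
\end{proof}

We call $\nu$ \emph{$(\kappa,R)$-regular} if $G\ge\kappa\rho$ on $B_R$.

\subsection{The effect of a depletion}

\begin{lemma}\label{remove}
For any depletion $s$ and any $A\subseteq\ZZ^4$,
\begin{equation}\label{hit}
\mu_s^{xy}(\g\text{ visits }A)\le C\sum_{z\in A}\rho(x-z)\rho(z-y),
\end{equation}
and
\begin{equation}\label{exit}
\mu_s^{xy}(\g\text{ leaves }B_R)\le C/R,\qquad x,y\in B_{R/2}.
\end{equation}
If $s\le s'$ and $s=s'$ off $A$, then
\begin{equation}\label{diff}
0\le G_s(x,y)-G_{s'}(x,y)\le\mu_s^{xy}(\g\text{ visits }A).
\end{equation}
\end{lemma}

\begin{proof}
A backbone visiting $z\ne x$ may be cut at a jump into $z$, and each piece then
contributes at most $G\le C\rho$. This gives \eqref{hit}. Taking
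$A=\{z:|z|=R+1\}$ gives \eqref{exit}. By \eqref{attract}, $\mu_{s'}^{xy}\ge\mu_s^{xy}$
on the backbones that avoid $A$, and \eqref{diff} follows.
\end{proof}

\section{The switching lemma}\label{sec-sw}

\subsection{Orientations and switching}
As in \cite[Sect.\ 4.1]{bg}, we take two copies of the system and fix the union of
their bonds. The ways of sharing this union between the copies turn out to be
indexed by pairs of orientations.

\begin{theorem}[Switching lemma]\label{sl}
Let $s\le s'$ be depletions, let $u\ne v$, and let $W$ be a finite set containing
neither $u$ nor $v$. There exist vectors $\bn(w)$, $w\in W\cup\{u,v\}$, in a real
Hilbert space such that, for $w,w'\in W$,
\begin{gather*}
\|\bn(u)\|^2=\|\bn(v)\|^2=G_s(u,v),\qquad(\bn(u),\bn(v))=G_{s'}(u,v),\\
(\bn(v),\bn(w))=G_s(u,w)G_{s'}(w,v),\qquad(\bn(u),\bn(w))=G_{s'}(u,w)G_s(w,v),\\
(\bn(w),\bn(w'))=\el\ph_u\ph_v\bph_w\bph_{w'}\er_s\,G_{s'}(w,w').
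\end{gather*}
\end{theorem}

\begin{proof}
The right sides form a symmetric matrix $M$ indexed by $W\cup\{u,v\}$. It suffices
to show that $M$ is positive semi-definite, and to do so in a finite set $\La$.

Let $r_xe^{i\theta_x}$ and $r_x'e^{i\theta_x'}$ be independent fields with
depletions $s$ and $s'$, and put $p_x^\pm=\frac12(r_x\pm r_x')$. To each index $w$ we
attach:
\begin{itemize}
\item the charge $c^w=1_u+1_v-2\cdot1_w$;
\item for $x\in\{u,v\}$, the sign $\epsilon_x^w$, equal to $-1$ if $w=x$ and to $+1$
otherwise;
\item the factor $f^w$, equal to $r_wr_w'$ if $w\in W$ and to $1$ otherwise.
\end{itemize}
By inspection of the cases, $M(w,w')$ is the expectation of
$$
f^wf^{w'}\prod_{x\in\{u,v\}}\bigl(p_x^++\epsilon_x^w\epsilon_x^{w'}p_x^-\bigr)
\exp\Bigl\{\tfrac i2(c^w+c^{w'})\cdot\theta+\tfrac i2(c^w-c^{w'})\cdot\theta'\Bigr\}.
$$

Expand the two Boltzmann factors in power series. A term consists of a multigraph
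$m$, with $m_e$ bonds over the edge $e$ and weight $\prod_e2^{-m_e}/m_e!$, together
with a direction and a copy for each bond. Let $o$ be the orientation of $m$ given
by these directions. Let $o'$ be obtained from $o$ by reversing the bonds of the
second copy. For given $m$, the pair $(o,o')$ determines the directions and the
copies, and every pair of orientations arises once. Write $\partial o$ for
in-degree minus out-degree. Integration over $\theta$ and $\theta'$ imposes exactly
the conditions
$$
\partial o=c^w,\qquad\partial o'=c^{w'}.
$$

Encode $o$ and $o'$ by signs, relative to a reference orientation. A bond belongs
to the first copy if and only if its two signs agree. Thus an end $h$ of a bond,
situated at $x$, contributes the radial factor $p_x^++o_ho_h'p_x^-$. We regard $u$
and $v$ as carrying one extra end each, with $o_h=\epsilon_x^w$ and
$o_h'=\epsilon_x^{w'}$. Expanding the product over all ends, we obtain
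\begin{multline}\label{gram}
Z_\La(s)Z_\La(s')M(w,w')\\
=\sum_m\prod_e\frac{2^{-m_e}}{m_e!}\sum_SN^w(m,S)N^{w'}(m,S)\int f^wf^{w'}\,d\Pi_{m,S}.
\end{multline}
Here $S$ ranges over sets of ends,
$N^w(m,S)=\sum_{o:\,\partial o=c^w}\prod_{h\in S}o_h$, and $\Pi_{m,S}$ is a product over
$x$ of signed measures of the form
$$
(p_x^+)^k(p_x^-)^l\,\nu_{s_x}(d\xi)\,\nu_{s_x'}(d\xi'),\qquad\xi=r_x^2,\ \xi'=(r_x')^2.
$$

Each $f^w$ is symmetric under every exchange $r_x\leftrightarrow r_x'$, so these
signed measures may be replaced by their symmetrizations. The latter are
non-negative. This is clear for even $l$. For odd $l$, it holds because
$$
\nu_{s_x}(d\xi)\nu_{s_x'}(d\xi')\ge\nu_{s_x}(d\xi')\nu_{s_x'}(d\xi)\qquad\text{on }\{\xi>\xi'\}.
$$
Indeed, in the quartic case $d\nu_{s_x'}/d\nu_{s_x}$ is decreasing, and in the XY
case the right side vanishes. Therefore \eqref{gram} is a sum of Gram matrices.
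\end{proof}

\subsection{Applications of switching}
We shall show that $\bn(u)$ or $\bn(v)$ is close to an average of the $\bn(w)$,
provided $w$ ranges over many scales. For integers $r,n\ge1$, let
$$
W(r,n)=\{w:r<|w|\le2^nr\},\qquad
\pi_w=\frac{\rho(w)^2}{\sum_{w'\in W(r,n)}\rho(w')^2},\qquad
\alpha_w=\frac{\pi_w}{G(w)}.
$$
The normalizing sum lies between $cn$ and $Cn$. If $\nu$ is $(\kappa,2^nr)$-regular,
then $\alpha_w\le C_\kappa\rho(w)/n$. Here and below, $C_\kappa$ depends on $\kappa$
only.

\begin{lemma}\label{window}
Let $\nu$ be $(\kappa,2^nr)$-regular and $W=W(r,n)$. Let $s\le s'$, let $u,v\notin W$
be distinct, and put $h=G_s(0,v)$. Assume that, for some $\eta\le1$,
\begin{alignat}{2}
|G_s(u,w)-G(w)|&\le\eta\rho(w),\qquad&&w\in W,\label{H1}\\
|G_s(w,v)-h|&\le\eta\rho(v),&&w\in W\cup\{u\}.\label{H2}
\end{alignat}
Write $\eta'=C_\kappa(\eta+1/n)^{1/2}$.

(a) If $|G_{s'}(w,v)-h|\le\eta\rho(v)$ for $w\in W$, then
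$$
\Bigl|G_{s'}(u,v)-h\sum_w\alpha_wG_{s'}(u,w)\Bigr|\le\eta'\rho(v).
$$

(b) If $|G_{s'}(u,w)-G(w)|\le\eta\rho(w)$ for $w\in W$, then
$$
\Bigl|G_{s'}(u,v)-\sum_w\pi_wG_{s'}(w,v)\Bigr|\le\eta'\rho(v).
$$
\end{lemma}

\begin{proof}
We show first that
\begin{equation}\label{kernel}
2\sum_{w,w'\in W}\pi_w\pi_{w'}\frac{G(w-w')}{G(w')}\le1+\frac{C_\kappa}n.
\end{equation}
By Lemma \ref{two}(b), the ratio is at most $1+C_\kappa|w|/|w'|$ if $|w|\le|w'|/2$,
and at most $C_\kappa\rho(w-w')/\rho(w')$ otherwise. The pairs with $|w|\le|w'|/2$
have $(\pi\times\pi)$-measure at most $\frac12$. For each $w'$,
$$
\sum_{|w|\le|w'|/2}\rho(w)^2\frac{|w|}{|w'|}
+\sum_{|w|>|w'|/2}\rho(w)^2\frac{\rho(w-w')}{\rho(w')}\le C,
$$
and \eqref{kernel} follows.

Let $T=\sum_w\alpha_w\bn(w)$. By Theorem \ref{sl}, and the inequality $\Delta_s\ge0$
of Theorem \ref{rep},
$$
\|T\|^2\le2\sum_{w,w'}\alpha_w\alpha_{w'}G_s(u,w)G(w-w')G_s(w',v).
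$$
Note that $h\le C\rho(v)$. By \eqref{H1}--\eqref{kernel}, each of $\|T\|^2$,
$\|\bn(u)\|^2$, $\|\bn(v)\|^2$ is at most $h+C_\kappa(\eta+1/n)\rho(v)$.

In case (a),
$$
(T,\bn(v))=\sum_w\alpha_wG_s(u,w)G_{s'}(w,v)\ge h-C_\kappa\eta\rho(v),
$$
so that $\|T-\bn(v)\|^2\le C_\kappa(\eta+1/n)\rho(v)$. We take the inner product of
$T-\bn(v)$ with $\bn(u)$, and obtain by the Cauchy--Schwarz inequality that
$$
\Bigl|G_{s'}(u,v)-\sum_w\alpha_wG_{s'}(u,w)G_s(w,v)\Bigr|\le\eta'\rho(v).
$$
By \eqref{H2}, we may replace $G_s(w,v)$ by $h$, at the cost of increasing
$C_\kappa$.

In case (b), we find likewise that $(T,\bn(u))\ge h-C_\kappa\eta\rho(v)$. We take
the inner product of $T-\bn(u)$ with $\bn(v)$, and use \eqref{H1}.
\end{proof}

It follows that depletions near the two ends of a long backbone act almost
independently.

\begin{theorem}[Mixing]\label{mix}
For $\kappa,\eps>0$ and $r\ge1$, there exists $R\ge2r$ such that the following
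holds for every $(\kappa,R)$-regular $\nu$. There is a function $\psi$ with values in
$[0,C_\kappa]$ such that
\begin{align}
|G_{s_2}(u,v)-G_{s_2}(0,v)|&\le\eps\rho(v),\label{mix1}\\
|G_{s_1+s_2}(u,v)-\psi(s_1,u)G_{s_2}(0,v)|&\le\eps\rho(v),\label{mix2}
\end{align}
whenever $u\in B_r$, $v\notin B_R$, the depletion $s_1$ is supported in $B_r$, and
the depletion $s_2$ vanishes on $B_R$.
\end{theorem}

\begin{proof}
Choose $n$ and $\eta$ such that $\eta'\le\eps/2$ in Lemma \ref{window}. We use
$W=W(r_1,n)$, where $r_1$ is chosen large given $r,\eta$, and $R$ is then chosen large
given $r_1,n,\eta$.

For \eqref{mix1}, take $s=0$ and $s'=s_2$. Conditions \eqref{H1}--\eqref{H2} hold by
Lemma \ref{two}(b). By \eqref{exit}--\eqref{diff},
\begin{equation}\label{far}
0\le G_{s_1}(u,w)-G_{s_1+s_2}(u,w)\le C/R,\qquad w\in W.
\end{equation}
The case $s_1=0$ shows that Lemma \ref{window}(b) applies. Thus $G_{s_2}(u,v)$ lies
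within $\frac12\eps\rho(v)$ of a quantity that does not depend on $u\in B_r$, and
\eqref{mix1} is proved.

For \eqref{mix2}, take $s=s_2$ and $s'=s_1+s_2$. Condition \eqref{H1} holds by
\eqref{far} and Lemma \ref{two}(b). Condition \eqref{H2} holds for large $R$, by
\eqref{mix1} applied with $2^nr_1$ in place of $r$ and $\eta/2$ in place of $\eps$. By
\eqref{hit} and \eqref{diff},
$$
0\le G_s(w,v)-G_{s'}(w,v)\le Cr^4\rho(w)\rho(v)\le\tfrac12\eta\rho(v),\qquad w\in W.
$$
Therefore Lemma \ref{window}(a) applies. Together with \eqref{far}, it gives
\eqref{mix2} with $\psi(s_1,u)=\sum_w\alpha_wG_{s_1}(u,w)$.
\end{proof}

\section{Proof of Theorem \ref{avoid}}\label{sec-pf}

The proof is by contradiction. If two backbones avoid one another with appreciable
weight, we show that each has the density of a simple random walk on every scale.
Its visits to widely separated scales are almost uncorrelated, by Theorem
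\ref{mix}. In four dimensions, two such paths must meet.

Suppose then that there exist $\delta>0$, $a\sim0$, subcritical measures $\nu_j$, and
points with $|x_j|,|x_j'|\to\oo$, such that
$Q_a(x_j,x_j')\ge\delta\rho(x_j)\rho(x_j')$. In this section, constants may depend
on $\delta$, and the dependence of $G$ and $\mu$ on $j$ is suppressed. Since
$Q_a(x,x')\le G(x-a)G(x')$, Lemma \ref{two}(b) implies for large $j$ that
\begin{equation}\label{lower}
G(x_j)\ge c\rho(x_j),\qquad G(x_j')\ge c\rho(x_j').
\end{equation}
By Lemma \ref{two}(c), there exists $\kappa>0$ such that, for each $R$, the measure
$\nu_j$ is $(\kappa,R)$-regular for all large $j$. Let $P_j$ and $P_j'$ be the
probability measures obtained by normalizing $\mu^{ax_j}$ and $\mu^{0x_j'}$. Then
\begin{equation}\label{hyp}
(P_j\times P_j')(\g\text{ and }\g'\text{ do not meet})\ge c_0
\end{equation}
for some $c_0>0$.

Let $V(y,e,x)=\mu^{yx}(N_e)$. Take $r$ such that $y,e^\pm\in B_{r/2}$, let $\eps>0$,
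and let $R$, $\psi$ be as in Theorem \ref{mix}. In the first expression of
\eqref{cut}, we discard the backbones that leave $B_r$, using \eqref{exit}, and apply
\eqref{mix2} with $s_2=0$ to the others. For $|x|>R$ and large $j$, this gives
\begin{equation}\label{forget}
V(y,e,x)=\cV G(x)+O\bigl((\eps+1/r)\rho(x)\bigr),
\end{equation}
where
\begin{equation}\label{calV}
\cV=\tfrac12\int_{\g\subseteq B_r}\psi(t,e^+)\,\mu^{ye^-}(d\g)
\end{equation}
does not depend on $x$. By passing to a subsequence, we may assume that the limits
$$
m(y,e)=\lim_{j\to\oo}\frac{V(y,e,x_j)}{G(x_j)}
$$
exist for all $y$ and $e$. By \eqref{lower}, \eqref{forget} and Lemma \ref{two}(b),
the limit is unchanged if $x_j$ is replaced by $x_j'$ or by a fixed translate of
$x_j$. Writing $m(e)=m(0,e)$, we deduce that
\begin{equation}\label{m}
P_j(N_e)\to m(a,e),\quad P_j'(N_e)\to m(e),\quad m(y,e)=m(e-y),\quad m(e)\le C\rho(e).
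\end{equation}

\begin{lemma}\label{dense}
There exist $D\ge2$ and $c>0$ such that
$$
\sum_{r<|e|\le Dr}m(e)^2\ge c,\qquad r\ge1.
$$
\end{lemma}

\begin{proof}
Let $r,K\ge2$ and $n\ge1$. The constants in this proof do not depend on $r$, $K$,
$n$. Let $\g$ have law $P_j$, with local time $t$ and range $A$, and let $\tin$ be the
restriction of $t$ to $B_r$. By \eqref{attract} and Lemma \ref{mono}(a),
$$
\mu^{0x_j'}(\g'\text{ avoids }A)\le G_t(0,x_j')\le G_{\tin}(0,x_j').
$$
We apply Lemma \ref{window}(a) with $W=W(Kr,n)$, $s=0$, $s'=\tin$, $u=0$, $v=x_j'$. By
Lemmas \ref{two}(b) and \ref{remove}, its inequalities hold with
$\eta=C|A\cap B_r|/(Kr)^2+o(1)$ as $j\to\oo$. Therefore
$$
\frac{G_{\tin}(0,x_j')}{G(x_j')}\le\sum_w\alpha_wG_{\tin}(0,w)+C(\eta+1/n)^{1/2}.
$$
This holds also when $\eta>1$, since the left side is at most $1$. By \eqref{hit},
$P_j(|A\cap B_r|)\le Cr^2$ for large $j$. By \eqref{hyp} and Jensen's inequality,
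\begin{equation}\label{d1}
c_0\le\sum_w\alpha_wP_j\bigl(G_{\tin}(0,w)\bigr)+C(K^{-2}+1/n)^{1/2}+o(1).
\end{equation}

We now restore the outer part of $\g$. By Lemma \ref{remove},
\begin{equation}\label{d2}
G_{\tin}(0,w)\le G_t(0,w)+C\sum_{y\in A\setminus B_r}\rho(y)\rho(y-w).
\end{equation}
By the second expression in \eqref{cut}, applied to the edge $e_0=(0,a)$,
\begin{equation}\label{d3}
P_j\bigl(G_t(0,w)\bigr)=\frac{2V(w,e_0,x_j)}{G(x_j-a)}\to2m(e_0-w).
\end{equation}

The sum in \eqref{d2} is split at $|y|=M$, where $M=2^nK^2r$. By \eqref{hit}, the
terms with $|y|>M$ have total expectation at most
$$
C\sum_{|y|>M}\rho(y)^3\,\frac{\rho(y-x_j)}{\rho(x_j)}\le CM^{-2}+o(1).
$$
Since $\sum_w\alpha_w\le C(2^nKr)^2$, they contribute at most $CK^{-2}+o(1)$ to
\eqref{d1}. For $r<|y|\le M$, we use the bounds
$$
\limsup_jP_j(y\in A)\le\sum_{e:\,e^+=y}m(e-a),\qquad
\sum_w\alpha_w\rho(y-w)\le C.
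$$
The second of these holds because each of the $n$ dyadic shells of $W$ contributes
at most $C/n$. On substituting into \eqref{d1}, letting $j\to\oo$, and recalling that
$\alpha_w\le C\rho(w)$, we obtain
$$
c_0\le C(K^{-2}+1/n)^{1/2}+C\sum_{r/2<|e|\le2M}m(e)\rho(e).
$$
Fix $K$ and $n$ such that the first term is at most $c_0/2$. Since $\sum\rho(e)^2$
over the given range is bounded uniformly in $r$, the lemma follows by the
Cauchy--Schwarz inequality.
\end{proof}

Let $m_2(a;e,f)=\limsup_jP_j(N_eN_f)$ and $m_2(0;e,f)=\limsup_jP_j'(N_eN_f)$.

\begin{lemma}\label{indep}
Let $y\in\{0,a\}$. For all directed edges $e$, $f$,
\begin{equation}\label{i1}
m_2(y;e,f)\le C\bigl(\rho(e)+\rho(f)\bigr)\rho(e^+-f^+).
\end{equation}
For fixed $e$, as $|f|\to\oo$,
\begin{align}
m(y,f)&=m(f)+o(\rho(f)),\label{i2}\\
m_2(y;e,f)&\le m(y,e)m(f)+o(\rho(f)).\label{i3}
\end{align}
\end{lemma}

\begin{proof}
Let $x=x_j$ if $y=a$, and $x=x_j'$ if $y=0$. Cutting at two jumps gives
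$$
\mu^{yx}(N_eN_f)=V_2(e,f)+V_2(f,e)+1\{e=f\}V(y,e,x),
$$
where, on integrating out the middle piece,
\begin{equation}\label{V2}
V_2(e,f)=\tfrac14\int\mu^{f^+x}(d\g_2)\int\mu_{t_2}^{ye^-}(d\g_1)\,G_{t_1+t_2}(e^+,f^-).
\end{equation}
Thus $V_2(e,f)\le C\rho(e)\rho(e^+-f^+)\rho(x)$ for large $j$, and \eqref{i1} follows.

Let $r$, $\eps$, $R$, $\psi$ be as in \eqref{forget}, and let $|f|>2R+2$. For large
$j$, by \eqref{hit},
\begin{equation}\label{out}
\mu^{f^+x}(\g_2\text{ visits }B_R)\le CR^4\rho(f)\rho(x).
\end{equation}
By the second expression in \eqref{cut}, together with \eqref{out} and \eqref{mix1},
$$
|V(y,f,x)-V(0,f,x)|\le C\bigl(\eps+R^4\rho(f)\bigr)\rho(f)\rho(x).
$$
We divide by $G(x)$ and let $j\to\oo$. Since $\eps$ is arbitrary, this proves
\eqref{i2}.

We turn to \eqref{i3}. The term $V_2(f,e)$ is at most $C\rho(f)^2\rho(x)$, and is
negligible. In \eqref{V2}, the integrand is at most $C\rho(f)$, and we make three
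changes.

First, we discard those $\g_2$ that visit $B_R$. By \eqref{out}, the error is at most
$CR^4\rho(f)^2\rho(x)$.

Secondly, we discard those $\g_1$ that leave $B_r$. By \eqref{exit}, the error is at
most $(C/r)\rho(f)\rho(x)$.

Thirdly, we replace $\mu_{t_2}^{ye^-}$ by $\mu^{ye^-}$. On the remaining $\g_1$, the
first measure dominates the second, by \eqref{attract}. Their difference has mass at
most
$$
G_{t_2}(y,e^-)-\mu^{ye^-}(\g_1\subseteq B_r)\le\mu^{ye^-}(\g_1\text{ leaves }B_r)\le C/r,
$$
so the error is again at most $(C/r)\rho(f)\rho(x)$.

We may now apply \eqref{mix2} with $s_1=t_1$ and $s_2=t_2$. The double integral
factorizes, and by \eqref{calV} and \eqref{cut},
$$
V_2(e,f)\le\cV\cdot V(0,f,x)+C\bigl(\eps+1/r+R^4\rho(f)\bigr)\rho(f)\rho(x).
$$
By \eqref{forget}, $\cV=m(y,e)+O(\eps+1/r)$ for large $j$. We divide by $G(x-y)$ and
let $j\to\oo$, and then $|f|\to\oo$. Since $r$ may be taken arbitrarily large and
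$\eps$ arbitrarily small, \eqref{i3} follows.
\end{proof}

We can now complete the proof of Theorem \ref{avoid}. Fix $N\ge1$. For radii
$r_1<\dots<r_N$, to be chosen, let
$$
\cA_k=\{e:r_k<|e|\le r_k^2\},\qquad b_k=\sum_{e\in\cA_k}m(a,e)m(e).
$$
Note that $\sum_{e\in\cA_k}\rho(e)^2\le C\log r_k$. By Lemma \ref{dense} and
\eqref{i2}, if $r_1$ is large then $b_k\ge c\log r_k$ for all $k$. Let
$$
X_k=\frac1{b_k}\sum_{e\in\cA_k}N_e(\g)N_e(\g'),\qquad X=\frac1N\sum_{k=1}^NX_k,
$$
and let $E_j$ denote expectation under $P_j\times P_j'$. By \eqref{m},
$E_j(X_k)\to1$. By \eqref{i1},
$$
\limsup_jE_j(X_k^2)\le\frac C{b_k^2}\sum_{e,f\in\cA_k}\rho(e)^2\rho(e^+-f^+)^2\le C,
$$
where $C$ depends neither on $N$ nor on the radii. If $k<l$, then by
\eqref{i2}--\eqref{i3}, as $r_l\to\oo$ with $r_k$ fixed,
$$
\sum_{e\in\cA_k}\sum_{f\in\cA_l}m_2(a;e,f)\,m_2(0;e,f)\le b_kb_l+o(\log r_l).
$$
We may therefore choose the radii successively in such a way that
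$\limsup_jE_j(X_kX_l)\le1+1/N$ for all $k<l$. Hence
$$
\limsup_jE_j\bigl((1-X)^2\bigr)\le C/N.
$$
If $\g$ and $\g'$ do not meet, then $X=0$. For large $N$, this contradicts
\eqref{hyp}. \qed

\section{Consequences of the estimate}\label{sec-cons}

By \eqref{wick}, the deviation from Wick's law on the scale $L$ is controlled by
$$
\cI_L=\frac1{\Sigma_L^2}\sum_{x,y,x',y'\in B_L}I(x,y;x',y').
$$

\begin{theorem}\label{tree}
For all subcritical $\nu$, all $L\ge2$, and $1\le R\le L$,
$$
\cI_L\le C\bigl(q(R)+R^2/L^2\bigr).
$$
\end{theorem}

\begin{proof}
Let $H(x)=1\{x=0\}+\frac12\sum_{a\sim0}G(x-a)$. Suppose $\g\in\Gamma(x,y)$ meets
$\g'\in\Gamma(x',y')$, and let $z$ be the first vertex of $\g$ in the range of $\g'$.
We cut $\g'$ at the end of its first stay at $z$. If $z\ne x$, we cut $\g$ at its
first jump into $z$. The two initial pieces then do not meet. On integrating out the
final pieces,
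\begin{align}
I(x,y;x',y')\le{}&G(x-y)G(x'-x)H(y'-x)\label{first}\\
&+\tfrac12\sum_z\sum_{a\sim0}Q_a(x-z,x'-z)\,G(y-z)H(y'-z).\nonumber
\end{align}

Let $\Theta(z)=(1+|z|/L)^{-2}$. By Lemma \ref{two}(a) and \eqref{mms},
$$
\Sigma_L\ge cL^4\chi_L,\qquad\sum_{y\in B_{L+1}}G(y-z)\le C\chi_L\Theta(z).
$$
Consequently $\sum_{y'\in B_L}H(y'-z)\le C(1+\chi_L)\Theta(z)$. Note also that
$\sum_z\Theta(z)^4\le CL^4$.

The first term of \eqref{first} contributes at most $C(1+\chi_L)/L^4\le C/L^2$ to
$\cI_L$. If $\chi_L\le1$, we bound $Q_a$ by the product of the two total masses, and
the second term contributes at most $C\chi_L(1+\chi_L)/L^4\le C/L^2$.

Suppose finally that $\chi_L>1$. We separate the terms in which $x$ or $x'$ lies
within distance $R$ of $z$, to obtain
$$
\sum_{x,x'\in B_L}Q_a(x-z,x'-z)\le C\bigl(q(R)L^4+R^2L^2\bigr)\Theta(z)^2.
$$
The second term of \eqref{first} therefore contributes at most $C(q(R)+R^2/L^2)$.
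\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eps_L$ be the supremum of $\cI_L$ over all subcritical $\nu$. By Theorems
\ref{avoid} and \ref{tree}, with $R=\lfloor\sqrt L\rfloor$, we have $\eps_L\to0$. Let
$T=\Sigma_L^{-1/2}\sum_xf(x/L)\ph_x$, so that $Y=\Re T$. Since $|f|\le1$, Theorem
\ref{rep} gives
\begin{equation}\label{mom}
\bigl|\el|T|^{2n}\er-n!\,\el|T|^2\er^n\bigr|\le n!\binom n2\eps_L.
\end{equation}
The correlations of a critical measure are the limits of those of subcritical
measures, as may be seen by exchanging two increasing limits. Thus \eqref{mom} holds
for critical $\nu$ also.

By rotation-invariance, $\el Y^2\er=\frac12\el|T|^2\er$ and
$$
\el e^{\zeta Y}\er=\sum_{n\ge0}\frac{\zeta^{2n}}{4^n(n!)^2}\el|T|^{2n}\er.
$$
By \eqref{mom}, this differs from $e^{\zeta^2\el Y^2\er/2}$ by at most
$$
\eps_L\sum_{n\ge2}\binom n2\frac{|\zeta|^{2n}}{4^nn!}=\tfrac1{32}\eps_L|\zeta|^4e^{|\zeta|^2/4}.\qedhere
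$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{triv}]
Let $f$ vanish outside $[-k,k]^4$ and satisfy $|f|\le k$, where $k$ is a positive
integer. With $\tilde f(x)=f(kx)/k$,
$$
Y_{f,L}=k\,(\Sigma_{kL}/\Sigma_L)^{1/2}\,Y_{\tilde f,kL}.
$$
By Lemma \ref{two}(a), which extends to critical $\nu$ by taking limits,
$\Sigma_{kL}\le Ck^6\Sigma_L$. Hence the variances of the $Y_{f,L_j}$ are bounded. By
Theorem \ref{main} with imaginary $\zeta$, their limit law is a centred, possibly
degenerate, Gaussian. Since $Y_{f,L}$ is real-linear in $f$, the same holds for the
joint laws.
\end{proof}

\begin{remark}
The proof of Theorem \ref{avoid} supplies no rate of convergence, whereas \cite{adc}
obtains a negative power of $\log L$ for one-component fields. We have not identified
the covariance of the limit, nor considered the ordered phase. Fields with three or
more components are not covered, since Lemma \ref{mono} and Theorem \ref{sl} both use
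the fact that the spin directions form an abelian group.
\end{remark}

\end{document}
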